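\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\bar{\mathbb{F}}}
\newcommand{\ZN}{\mathbb{Z}}
\newcommand{\QN}{\mathbb{Q}}
\newcommand{\RN}{\mathbb{R}}
\newcommand{\CN}{\mathbb{C}}
\newcommand{\NP}{\ensuremath{\mathbf{NP}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ot}{\otimes}
\DeclareMathOperator{\rk}{rank}
\DeclareMathOperator{\col}{col}
\DeclareMathOperator{\unsat}{unsat}

\begin{document}

\title{The Complexity of Approximating Tensor Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, over every field and for every $\eps>0$, approximating the rank of a $3$-dimensional tensor within a factor of $2-\eps$ is \NP-hard. The best previous factor was about $1+1/1852$. The reduction is deterministic, and for algebraically closed fields it gives hardness for the existential theory of the field. With a smaller absolute factor, hardness for the existential theory holds over all fields.
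\end{abstract}

\section{Introduction}

The rank of a tensor $T\in\F^{d_1\times d_2\times d_3}$, written $\rk_\F(T)$, is the least number of terms $x\ot y\ot z$ over $\F$ that add up to $T$. H{\aa}stad~\cite{H90} proved that computing it is \NP-hard over $\QN$ and over finite fields. Schaefer and \v{S}tefankovi\v{c}~\cite{SS} determined the complexity exactly: the problem is complete for $\exists\F$, the class of problems that reduce to the existential theory of $\F$. Shitov~\cite{Sh} obtained the same result for integral domains.

These theorems distinguish rank $r$ from rank $r+1$, so they leave open whether the rank can be estimated. Song, Woodruff and Zhong~\cite{SWZ} ruled out approximation within some constant factor under the exponential time hypothesis. Bl\"aser, Ikenmeyer, Jindal and Lysikov~\cite{BIJL} and Swernofsky~\cite{Sw} proved \NP-hardness for a factor slightly above $1$. The best factor we are aware of is Swernofsky's $1+1/1852-\eps$. We know of no earlier inapproximability result for tensor rank at the level of $\exists\CN$, $\exists\RN$ or $\exists\QN$.

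Our main result raises the factor to $2-\eps$. A \emph{system} is a finite list of polynomial equations with integer coefficients, and $\Fb$ is the algebraic closure of $\F$.

\begin{theorem}\label{thm:two}
Fix a field $\F$ and $\eps>0$. Given a system $S$, one can construct in deterministic polynomial time a $3$-dimensional integer tensor $T$ and an integer $r\ge1$ so that
\begin{itemize}
\item[$(i)$] if $S$ has a solution in $\F$, then $\rk_\F(T)\le(1+\eps)r$;
\item[$(ii)$] if $S$ has no solution in $\Fb$, then $\rk_\F(T)\ge\rk_{\Fb}(T)\ge(2-\eps)r$.
\end{itemize}
\end{theorem}

At the price of a smaller gap we can replace $\Fb$ by $\F$. This strengthens the main theorem of~\cite{SS} for every field.

\begin{theorem}\label{thm:all}
There is an absolute constant $\gamma>0$ with the following property. Given a system $S$, one can construct in deterministic polynomial time a $3$-dimensional integer tensor $T$ and an integer $r\ge1$ so that, for every field $\F$, we have $\rk_\F(T)=r$ if $S$ has a solution in $\F$, and $\rk_\F(T)\ge(1+\gamma)r$ otherwise.
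\end{theorem}

Solvability of systems is complete for $\exists\F$~\cite{BFS}. Boolean satisfiability can be written as a system containing $x^2=x$ for every variable, and such a system has the same solutions in $\F$ and $\Fb$.

\begin{corollary}
Over every field $\F$, approximating tensor rank within $2-\eps$ is \NP-hard, and approximating it within any factor below $1+\gamma$ is $\exists\F$-hard. If $\F$ is finite or algebraically closed, approximating it within $2-\eps$ is $\exists\F$-hard.
\end{corollary}

Figure~\ref{fig} lists the usual fields. Recent preprints show that the existential theory of $\QN$ is undecidable~\cite{OAI,BB}. Combined with them, Theorem~\ref{thm:all} implies that no algorithm, whatever its running time, approximates rational tensor rank within a factor below $1+\gamma$.

\begin{figure}[htb]
\centering
\begin{tabular}{l|l|l|l}
$\F$ & exact rank~\cite{H90,SS,Sh} & factor below $1+\gamma$ & factor $2-\eps$\\\hline
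finite & \NP-complete & \NP-hard & \NP-hard\\
$\CN$ & $\exists\CN$-complete & $\exists\CN$-hard & $\exists\CN$-hard\\
$\RN$ & $\exists\RN$-complete & $\exists\RN$-hard & \NP-hard\\
$\QN$ & $\exists\QN$-complete & $\exists\QN$-hard & \NP-hard
\end{tabular}
\caption{Exact and approximate tensor rank.}\label{fig}
\end{figure}

As in the earlier reductions, a variable is represented by a slice of rank $1$. Each such slice adds $1$ to the rank whether or not $S$ is solvable, and this overhead is what keeps the known gaps small. In the proof of Theorem~\ref{thm:two} we spend exactly one slice for each of $r$ rows. If $S$ is solvable, the rows can be made to span very few dimensions. If it has no solution in $\Fb$, they stay almost independent for all values of the variables. An identity for rectangular matrix multiplication lets one slice per row do the work of many variables, and two counting arguments show that the extra freedom this creates cannot be exploited.

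\section{Definitions and Tools}

\subsection{Tensors}

We identify $\F^a\ot\F^b$ with the $a\times b$ matrices, and write $\col M$ for the column space of $M$. The rank of a tensor is at least the dimension of the span of its slices in any one direction. It is at most $s$ if those slices lie in the span of $s$ matrices of rank $1$.

\begin{lemma}[H{\aa}stad~\cite{H90}; in this form~{\cite[Section 3]{Sh}}]\label{lem:H}
Let $T$ have slices $A_1,\dots,A_c$ and $R_1,\dots,R_r$, where the $R_j$ are linearly independent and have rank $1$. Then $\rk_\F(T)=r+\min_x\rk_\F(T_x)$, where $x$ ranges over $\F^{r\times c}$ and $T_x$ has the $c$ slices $A_t+\sum_jx_{jt}R_j$.
\end{lemma}

The \emph{zero-pattern} of a list of polynomials at a point records which of them vanish there.

\begin{lemma}[R\'onyai, Babai, Ganapathy~\cite{RBG}]\label{lem:RBG}
Over any field, $M$ polynomials of degree at most $d$ in $N$ variables have at most $\binom{Md+N}{N}$ zero-patterns.
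\end{lemma}

This bound is at most $(Md+1)^N$, and also at most $(e(Md/N+1))^N$.

\subsection{Logic and Complexity}

A system is \emph{small} if each equation has degree at most $2$, at most four variables, and coefficients of absolute value at most $6$. Introducing variables for intermediate results makes any system small, in polynomial time and without affecting solvability in any field.

A \emph{constraint graph} of width $w$ is a multigraph whose vertices are to be labeled by elements of $\F^w$. Each edge carries a set of integer equations of degree at most $2$ in the $2w$ coordinates of its two ends. In a $d$-regular graph we count the $d$ directed edges leaving each vertex. For a system or a constraint graph, $\unsat_\F$ is the least fraction of equations or edges violated by an assignment over $\F$.

\begin{lemma}[Dinur~\cite{D}]\label{lem:prep}
There are absolute constants $d$, $\lambda<1$ and $\eta>0$ so that a small system $S$ with $m$ equations can be turned in polynomial time into a $d$-regular constraint graph $G$ of width $4$ with $O(m)$ vertices and the following properties. The constraints come from a fixed finite set. Every vertex has a loop carrying the equality constraint. The nontrivial eigenvalues of the random walk have absolute value at most $\lambda$. Over every field $\F$, the graph is satisfiable if $S$ is, and $\unsat_\F(G)\ge\eta\unsat_\F(S)$.
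\end{lemma}

This is Dinur's Preprocessing Lemma, applied to the incidence graph of equations and variables, with loops added.

A \emph{projection game} is a bipartite multigraph in which each edge carries a partial map from left labels to right labels. Its \emph{value} is the largest fraction of edges on which a labeling agrees with the map. In the $k$-fold repetition, vertices, edges and labels are $k$-tuples, and the maps act coordinatewise.

\begin{lemma}[Rao~\cite{Rao}; Dinur, Steurer~\cite{DS}]\label{lem:rep}
If a projection game has value at most $1-\eta$, its $k$-fold repetition has value at most $(1-\eta^2/16)^k$.
\end{lemma}

The constants in these two lemmas do not depend on the alphabet. A labeling uses only finitely many labels, so both lemmas hold for infinite alphabets.

\section{Hardness of Approximating Tensor Rank}

\subsection{A Gap for Polynomial Equations}

We first need a PCP theorem that holds over every field. Baartse and Meer~\cite{BM} proved PCP theorems in the Blum--Shub--Smale model, and Stade~\cite{St} proved one for $\exists\RN$. Like them we follow Dinur~\cite{D}. The powering step is a variant of Radhakrishnan's~\cite{Rad}. The tester is the classical one~\cite{BLR,ALMSS}, run on a box of integer points as in~\cite{St}. We give the proofs to make it clear that the field plays no role.

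Let $G$ be as in Lemma~\ref{lem:prep}. The graph $G^t$ has the same vertices. A label of $v$ consists of an \emph{opinion} in $\F^4$ about each vertex within distance $2t$ of $v$. For every walk $v_0,\dots,v_{2t}$ and every $1\le j\le 2t$ there is an edge $(v_0,v_j)$. It requires, for each $i<j$, that the opinion of $v_0$ about $v_i$ and the opinion of $v_j$ about $v_{i+1}$ satisfy the constraint of the step from $v_i$ to $v_{i+1}$. If $G$ is satisfiable, so is $G^t$.

\begin{lemma}\label{lem:power}
$\unsat_\F(G^t)=\Omega(\min\{t\cdot\unsat_\F(G),1\})$, with an absolute implied constant.
\end{lemma}
\begin{proof}
Fix a labeling of $G^t$. Start a random walk at $v$ whose length is uniform in $\{0,\dots,t-1\}$, and let $\mu_v$ be the distribution of the endpoint's opinion about $v$. Call a directed edge $(v,v')$ \emph{bad} if independent samples from $\mu_v$ and $\mu_{v'}$ violate it with probability at least $1/4$. Let $B$ be the set of tails of bad edges, and $b$ its density. If $v\notin B$, the loop at $v$ shows that $\mu_v$ has an atom of mass above $3/4$. These atoms satisfy every edge with both ends outside $B$, because $9/16>1/4$. Hence $\unsat_\F(G)\le2b$.

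For a random edge of $G^t$, let $N$ count the steps $i<j$ that are bad and violated. For each $0\le i,i'<t$ we have $j=i+i'+1$ with probability $1/(2t)$. Given this and the step from $v_i$ to $v_{i+1}$, the vertices $v_0$ and $v_j$ are the ends of independent walks of lengths $i$ and $i'$. So $\mathbb E N\ge \frac{t^2}{2t}\cdot\frac bd\cdot\frac14$. On the other hand, $N$ is at most the number of $i<2t$ with $v_i\in B$, and $\Pr[v_i,v_{i'}\in B]\le b(b+\lambda^{|i-i'|})$. Thus $\mathbb E N^2=O(t^2b^2+tb)$, and the lemma follows from $\Pr[N>0]\ge(\mathbb EN)^2/\mathbb EN^2$.
\end{proof}

For $a\in\F^w$ let $H(a)$ list the values at $a$ of all linear forms with coefficients $0$ and $1$. If $a\ne a'$, then $H(a)$ and $H(a')$ differ in at least half of their positions.

\begin{lemma}\label{lem:test}
For every edge constraint of width $w$ there is a small system in two lists $A,A'$ of $2^w$ variables, and some auxiliary variables, for which the following holds over every field. If $(a,a')$ satisfies the constraint, then $(A,A')=(H(a),H(a'))$ extends to a solution. If an assignment violates less than $1/600$ of the equations, then $A$ and $A'$ are within relative distance $0.05$ of $H(a)$ and $H(a')$ for some $(a,a')$ satisfying the constraint.
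\end{lemma}
\begin{proof}
View the integer polynomials of degree at most $2$ in $y_1,\dots,y_{2w}$ as a lattice with the monomials as basis. Let $u,u'$ denote random linear forms with coefficients $0$ and $1$, and $h$ the sum of a random subset of the polynomials of the constraint. Let $B_0$ be a box centered at $0$ that contains $1$ and all possible $u$, $uu'$ and $h$. Let $B\supseteq B_0$ be a centered box so large that a shift by any element of $B_0$ changes the uniform distribution on $B$ by at most $0.01$ in total variation.

Take a variable $\pi(z)$ for each $z\in B+B+B$, and write $D_f(z)=\pi(z+f)-\pi(z)$. With $z,z'$ uniform in $B$, we use six tests of equal weight:
\begin{gather*}
\pi(z)+\pi(z')=\pi(z+z'),\qquad D_1(z)=1,\qquad D_{uu'}(z)=D_u(z)D_{u'}(z),\\
D_h(z)=0,\qquad D_u(z)=A(u),\qquad D_u(z)=A'(u).
\end{gather*}
In the last two, $u$ involves only the first, respectively the last, $w$ variables. Listing all outcomes with suitable multiplicities gives a small system. The first claim follows by putting $\pi(z)=z(a,a')$.

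Suppose each test fails with probability below $0.01$, and let $f\in B_0$. With probability at least $0.96$,
\[\pi(z+f)+\pi(z')=\pi(z+z'+f)=\pi(z)+\pi(z'+f),\]
and then $D_f(z)=D_f(z')$. So $D_f(z)$ takes some value $\ell(f)$ with probability at least $0.96$. The identity $D_{f+f'}(z)=D_f(z+f')+D_{f'}(z)$ gives $\ell(f+f')=\ell(f)+\ell(f')$ whenever $f,f',f+f'\in B_0$. Hence $\ell$ is the restriction of a $\ZN$-linear map.

The second test gives $\ell(1)=1$. By the third, $\ell(uu')\ne\ell(u)\ell(u')$ with probability at most $0.13$. A nonzero bilinear form is nonzero on at least a quarter of all pairs of $0/1$-vectors, so $\ell(y_iy_j)=\ell(y_i)\ell(y_j)$ for all $i,j$. Thus $\ell$ is evaluation at a point $(a,a')$. By the fourth test $\ell(h)\neq0$ with probability at most $0.05<1/2$, so this point satisfies the constraint. The last two tests give the distance bounds.
\end{proof}

\begin{lemma}\label{lem:pcp}
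There is an absolute $\gamma_0>0$ so that a system $S$ can be turned in polynomial time into a $d$-regular constraint graph $G$ of width $4$, with constraints from a fixed finite set, for which the following holds over every field $\F$. If $S$ is solvable then $G$ is satisfiable, and otherwise $\unsat_\F(G)\ge\gamma_0$.
\end{lemma}
\begin{proof}
We may assume that $S$ is small and has $m$ equations. Apply Lemma~\ref{lem:prep}, and pass to $G^t$. Replace each vertex by a list of variables, and each edge by the system of Lemma~\ref{lem:test}, repeating equations so that all edges contribute equally many. For fixed $t$ only finitely many different constraints occur. So the resulting small system $S'$ has $O(m)$ equations, and it is solvable if $S$ is. Decoding each list to a nearest $H(a)$ shows $\unsat_\F(S')\ge\unsat_\F(G^t)/600$. By Lemma~\ref{lem:power}, a suitable absolute $t$ gives $\unsat_\F(S')\ge\min\{2\unsat_\F(S),\gamma'\}$ for an absolute $\gamma'>0$. An unsolvable $S$ has $\unsat_\F(S)\ge1/m$. We repeat the construction $\lceil\log_2m\rceil$ times and apply Lemma~\ref{lem:prep} once more.
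\end{proof}

\subsection{A Minimum Rank Problem}

Theorem~\ref{thm:all} now needs only a reduction of linear size in which violated equations accumulate. Ours follows the plan of~\cite{SS}: every variable has a coefficient matrix of rank $1$, and extra variables cancel the unwanted entries.

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Take $G$ from Lemma~\ref{lem:pcp}. Using new variables, rewrite each edge constraint as $O(1)$ equations of the form
\[x_{b(e)}\,p_e(x)+q_e(x)=0,\]
where $p_e$ and $q_e$ are affine forms in $O(1)$ variables other than $x_{b(e)}$. For a linear equation, $p_e=0$ and $x_{b(e)}$ is a dummy variable. We get $m$ equations in $n=O(m)$ variables, each occurring in at least one and at most $O(1)$ equations. They have a solution in $\F$ if $S$ does. Otherwise every assignment violates $\Omega(m)$ of them.

Give each equation $e$ a new variable $z_e$ and two column indices $e$ and $\bar e$. Define three matrices, with zeros in all unspecified positions.
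\begin{itemize}
\item $U$ is $n\times2m$. We put $U_{ie}=x_i$ if $x_i$ occurs in $p_e$ or $q_e$, and $U_{b(e)\bar e}=x_{b(e)}$.
\item $V$ is $m\times n$. The entry $V_{ei}$ is the coefficient of $x_i$ in $z_ep_e+q_e+x_{b(e)}$.
\item $Z$ is $m\times2m$. We put $Z_{ee}=z_ep_e(0)+q_e(0)$ and $Z_{e\bar e}=-z_e$. Every other position at which $VU$ is not identically zero gets a new variable.
\end{itemize}
The matrix $A=\left(\begin{smallmatrix}I&U\\-V&Z\end{smallmatrix}\right)$ is affine in $s=O(m)$ variables. Each variable occurs in only one row, and some entry equals that variable up to sign. So the $s$ coefficient matrices have rank $1$ and are linearly independent. Let $T$ have these matrices and the constant part of $A$ as its slices, and put $r=s+n$. By Lemma~\ref{lem:H},
\[\rk_\F(T)=r+\min\rk(Z+VU).\]
The entries of $Z+VU$ at $(e,e)$ and $(e,\bar e)$ are $z_ep_e+q_e$ and $x_{b(e)}-z_e$. A solution of the equations therefore extends to an assignment with $Z+VU=0$. Conversely, each violated equation gives a nonzero row of $Z+VU$. Every column has $O(1)$ nonzero entries, and a basis chosen among the columns has a nonzero entry in every nonzero row. So if $S$ is unsolvable, the rank of $Z+VU$ is always $\Omega(m)=\Omega(r)$.
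\end{proof}

\subsection{A Covering Problem}

From here on $\F$ is fixed. A \emph{covering instance} of dimension $n$ consists of \emph{tests} and \emph{blocks}. Each test $\tau$ is incident with three blocks, written $\beta\sim\tau$, and each block with at least one test. For each incidence there is an $n\times n$ matrix $M_{\tau\beta}(y)$ of integer linear forms in $y=(y_1,\dots,y_n)$. One of the three blocks is the \emph{own block} of $\tau$, and its matrix is $y\ot e_1$. Subspaces $U_\beta\subseteq\Fb^n$ \emph{cover} $\tau$ if there is a $y\in\Fb^n$ with $y_1=1$ and $\col M_{\tau\beta}(y)\subseteq U_\beta$ for all $\beta\sim\tau$.

The next proof uses the flat extension argument of Curto and Fialkow~\cite{CF}. For an earlier use of moment matrices to create rank gaps, see Guruswami, Ren and Tang~\cite{GRT}.

\begin{lemma}\label{lem:cover}
For each $K\ge2$ there are an $n$ with $K\le n\le K^{O(\log K)}$ and a polynomial-time algorithm that, given a system $S$, either correctly reports that $S$ has no solution in $\Fb$, or constructs a covering instance of dimension $n$ with the following properties. Each block is incident with $O_K(1)$ tests, and
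\begin{itemize}
\item[$(i)$] if $S$ is solvable in $\F$, there are vectors $\alpha_\beta\in\F^n$ whose spans cover every test $\tau$, with witnesses $y^\tau\in\F^n$;
\item[$(ii)$] if $S$ is unsolvable in $\Fb$, then subspaces of dimension at most $K$ cover at most a $1/K$ fraction of the tests.
\end{itemize}
\end{lemma}
\begin{proof}
Take $G$ from Lemma~\ref{lem:pcp}. Form the projection game in which each edge of $G$, to be labeled by a satisfying pair of labels, is joined to its two ends. If $S$ is unsolvable in $\Fb$, its value over $\Fb$ is at most $1-\gamma_0/2$. By Lemma~\ref{lem:rep}, $k=O(\log K)$ repetitions bring the value down to $K^{-3}$. The tests are the edges of the repeated game. The blocks are its vertices, together with an own block for each test.

Consider a test $\tau$. Its left end has $8k$ variables $s_i$, subject to equations of degree at most $2$. Its right end has $4k$ variables, which $\tau$ identifies with some of the $s_i$. Let $P_j$ be the space of polynomials of degree at most $j$ in the $s_i$. Consider the linear functionals $\mu$ on $P_{4K}$ with $\mu(1)=1$ that vanish on $fP_{4K-2}$ for each of the equations $f=0$. If there are none, then $S$ is unsolvable in $\Fb$ and we report this. Otherwise put $n=(4K+1)^{8k}$, and write these functionals as $\{\mu_y:y_1=1\}$, where $\mu_y$ is linear in $y\in\Fb^n$ and defined over the prime field.

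For each end $\beta$ of $\tau$, let $M_{\tau\beta}(y)=(\mu_y(ff'))_{f,f'}$. Here $f'$ ranges over the monomials in $P_{2K}$, and $f$ over those in the variables of $\beta$. We pad with zeros and clear denominators. For $(i)$, take a satisfying labeling, let $\mu_y$ be evaluation at the left label, and let $\alpha_\beta$ list the values of the monomials at the label of $\beta$. For the own block take $\alpha_\beta=y^\tau$.

For $(ii)$, let subspaces $U_\beta$ of dimension at most $K$ be given. Call a label $\xi$ \emph{listed} at a vertex $\beta$ if $(f(\xi))_{\deg f\le K}$ lies in the projection of $U_\beta$ to the coordinates of degree at most $K$. Any $K+1$ distinct points give independent vectors, so at most $K$ labels are listed. We claim that every covered test is satisfied by a pair of listed labels. Choosing listed labels at random then satisfies each covered test with probability at least $K^{-2}$, which proves $(ii)$.

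Let $y$ witness that $\tau$ is covered. The form $\langle f,f'\rangle=\mu_y(ff')$ has rank between $1$ and $K$ on each of $P_K,\dots,P_{2K}$. So it has the same rank on $P_j$ and $P_{j+1}$ for some $K\le j<2K$. Let $Q$ be $P_{j+1}$ modulo the radical of the form; then $P_j$ maps onto $Q$. Define $Y_i[f]=[s_if]$ for $f\in P_j$. Since $\langle s_if,f'\rangle=\langle f,s_if'\rangle$ for $f,f'\in P_j$, this is a well-defined self-adjoint operator on $Q$. The $Y_i$ commute, because $\langle Y_iY_{i'}[f],[f']\rangle=\mu_y(s_is_{i'}ff')$.

Let $[h]$, with $h\in P_j$, be a common eigenvector with eigenvalues $\xi=(\xi_i)$. For $f\in P_{j+1}$ we have $[f]=f(Y)[1]$, and hence $\mu_y(fh)=f(\xi)\mu_y(h)$. As $[h]\ne0$, we may scale $h$ so that $\mu_y(h)=1$. It follows that $\xi$ satisfies the equations of the left end. The vectors $M_{\tau\beta}(y)h\in U_\beta$ show that $\xi$ and its restriction to the right end are both listed.
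\end{proof}

\subsection{Three Gadgets}

The first gadget replaces $k$ variables per row by one. Brockett and Dobkin~\cite{BD} discovered that a matrix product with small inner dimension needs only about one multiplication per output entry. We need a version in which one outer dimension is polynomial in the inner one.

\begin{lemma}\label{lem:thin}
Let $k$ and $1/\delta$ be positive integers, and $p=9k^2/\delta^2$. There are an integer $g$ and vectors $a_{iu}\in\ZN^k\ot\ZN^g$ $(i\le p,\ u\le g)$, nonzero over every field, with the following property. For all $c$ and all $Y_{il}\in\F^c$ $(i\le p,\ l\le k)$ there are $x_u\in\F^c$ so that the $pg$ matrices
\[\sum_l(e_l\ot e_u)\ot Y_{il}-a_{iu}\ot x_u\ \in\ \F^{kg}\ot\F^c\]
lie in the span of $\delta pg$ matrices of rank at most $1$.
\end{lemma}
\begin{proof}
Let $q=3k^2/\delta=\delta p/3$. Consider the lattice with a basis vector $b_J$ for each $J\subseteq[p]\times[k]$ of size at most $q$, and let $g$ be its dimension. For any $u\subseteq[p]\times[k]$ put
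\[e_u=\sum_{J\subseteq u,\ |J|\le q}b_J,\qquad x_u=\sum_{(i,l)\in u}Y_{il}.\]
The $e_u$ with $|u|\le q$ form a basis of the lattice, which we take as the standard basis of $\ZN^g$.

Let $u'$ be the symmetric difference of $u$ and $\{(i,l)\}$. Then $x_{u'}-x_u=\sigma Y_{il}$, where the sign $\sigma$ depends only on $u,i,l$. Therefore
\[e_u\ot Y_{il}=-\sigma e_{u'}\ot x_u+\sigma e_{u'}\ot x_{u'}+(e_u-e_{u'})\ot Y_{il}.\]
Put $a_{iu}=-\sum_l\sigma\, e_l\ot e_{u'}$. It is nonzero, since every $e_{u'}$ contains $b_\emptyset$ with coefficient $1$. The vector $e_u-e_{u'}$ involves only those $b_J$ with $(i,l)\in J$. So the matrices of the lemma lie in the span of the matrices $(e_l\ot e_{v})\ot x_{v}$ with $|v|\le q+1$ and the matrices $(e_l\ot b_J)\ot Y_{il}$ with $(i,l)\in J$. Their number is at most $k(g+gpk/q)+qg\le\delta pg$.
\end{proof}

The other two gadgets come from counting zero-patterns, a method familiar from lower bounds on minrank~\cite{ABGMM}. The next lemma says that after a random compression, almost all linear relations live in a small subspace. The bound on its dimension does not involve $d$ or $m$.

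\begin{lemma}\label{lem:rel}
Fix positive integers $d,m,\omega$ and a rational $\sigma>0$. For all sufficiently large $D$ with $\sigma D\in\ZN$ there are injective $0/1$-matrices $V_1,\dots,V_D:\Fb^m\to\Fb^{\sigma D}$ with the following property. Let $R_1,\dots,R_D\subseteq\Fb^d\ot\Fb^m$ be any subspaces of dimension at most $\omega$, and let
\[\mathcal R=\Big\{(\rho_j)\in\bigoplus_jR_j:\ \sum_j(I\ot V_j)\rho_j=0\Big\}.\]
Then there is a subspace $\Xi\subseteq\Fb^d$ of dimension at most $\lceil24\omega/\sigma\rceil$ so that the tuples with all $\rho_j\in\Xi\ot\Fb^m$ have codimension at most $d^3m$ in $\mathcal R$.
\end{lemma}
\begin{proof}
Put $\ell=\lceil24\omega/\sigma\rceil$ and $a=dm$. Choose the $0/1$-matrix $V=(V_1|\cdots|V_D)$ at random. Some $V_j$ fails to be injective with probability at most $D2^{m-\sigma D}=o(1)$. Regard a tuple as a $d\times mD$ matrix $\rho$, so that the relation reads $V\rho^{\mathsf T}=0$. We claim that with probability $1-o(1)$, for every choice of the $R_j$, the rows of any $a$ elements of $\mathcal R$ span fewer than $\ell a$ dimensions.

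If not, then linear combinations of these rows form a matrix $B$ with $\ell a$ rows that has an identity matrix in some set $J$ of columns. From $VB^{\mathsf T}=0$ we get $V_J=-V_{\bar J}B_{\bar J}^{\mathsf T}$, where $\bar J$ is the complement of $J$. The entries of $B$ are cubic polynomials in three groups of parameters: $D\omega a$ for spanning sets of the $R_j$, another $D\omega a$ for the $a$ tuples, and $\ell a^2d$ for the linear combinations. For large $D$ these are at most $N=3D\omega a$ parameters.

Fix $J$ and $V_{\bar J}$. The $M=\sigma D\ell a\ge8N$ entries of $V_J$ are $0$ or $1$, so they are determined by a zero-pattern of $M$ cubic polynomials. By Lemma~\ref{lem:RBG} there are at most $(e(3M/N+1))^N\le2^{0.8M}$ possibilities. The claim therefore fails with probability at most $(mD)^{\ell a}2^{-0.2M}=o(1)$.

Fix a good $V$, and let the $R_j$ be given. Select elements of $\mathcal R$ as long as each adds at least $\ell$ dimensions to the span $X$ of the rows selected so far. By the claim, fewer than $a$ are selected. With rows taken modulo $X$, every element of $\mathcal R$ now has rank less than $\ell$. Let $\rho^*$ have the largest rank $s$ modulo $X$, and let $\Xi$ be the column space of $\rho^*$ modulo $X$. Let $X'$ be spanned by $X$ and the rows of $\rho^*$, so $\dim X'\le ad$.

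We finish with an argument of Flanders~\cite{F}. Working modulo $X$, choose bases in which $\rho^*=\left(\begin{smallmatrix}I_s&0\\0&0\end{smallmatrix}\right)$. The lower right block of each $\rho\in\mathcal R$ is zero. Otherwise some minor of $t\rho^*+\rho$ of order $s+1$ would have a nonzero coefficient at $t^s$, and $\Fb$ is infinite. Hence $\mathcal R\subseteq\Xi\ot\Fb^{mD}+\Fb^d\ot X'$, and the codimension is at most $d\dim X'\le d^3m$.
\end{proof}

Lemma~\ref{lem:thin} has a price: it allows matrices to be substituted for the variables of the covering instance. The last gadget leads back from matrices to scalars. For $\mu\in\Fb^n\ot\Fb^c$, let $\nu(\mu)\in\Fb^c$ be its first row. For subspaces $\Xi\subseteq\Fb^n\ot\Fb^c$ and $C\subseteq\Fb^c$, and a $c\times p$ matrix $W$, put
\[Z(\Xi,W,C)=\{z\in\Fb^p:\ Wz\in\nu(\Xi\cap(\Fb^n\ot C))\}.\]

\begin{lemma}\label{lem:scalar}
Fix $0<\delta<1$ and $L\ge1$. Let $p$ be sufficiently large, $n\le p$, $c=p^4$, and $\kappa=\lceil12(L^2+2)\delta^{-1}\log_2c\rceil$. Suppose that $\Xi\subseteq\Fb^n\ot\Fb^c$ has dimension at most $Lc$, and that
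\begin{equation}\label{eq:hyp}
\dim\nu(\Xi\cap(U\ot\Fb^c))\le c/\kappa\quad\text{for all $U\subseteq\Fb^n$ with $\dim U\le\kappa$.}
\end{equation}
Call $W\in\{0,1\}^{c\times p}$ \emph{liftable} if $\dim Z(\Xi,W,C)\ge\delta p$ for some $C$ of dimension at most $Lp$. Then at most a $\delta$ fraction of all $W$ are liftable.
\end{lemma}
\begin{proof}
Let $s=\lceil\delta p\rceil$. For each liftable $W$ we fix the following data. Take $C$ as in the definition, and $z_1,\dots,z_s\in Z(\Xi,W,C)$ that restrict to the standard basis on some set $J=\{j_1,\dots,j_s\}$ of coordinates. Take $\mu_t\in\Xi\cap(\Fb^n\ot C)$ with $\nu(\mu_t)=Wz_t$. The columns of $W$ then satisfy
\begin{equation}\label{eq:pivot}
w_{j_t}=\nu(\mu_t)-\sum_{j\notin J}z_t(j)\,w_j .
\end{equation}
Go through $t=1,\dots,s$. Call $t$ \emph{heavy} if the rows of $\mu_t$ add more than $\kappa$ dimensions to the span of the rows of the earlier heavy $\mu_{t'}$, and \emph{light} otherwise. All rows lie in $C$, so at most $Lp/\kappa$ indices are heavy. For each light $t$ there are a subspace $U_t$ of dimension at most $\kappa$ and $n\times n$ matrices $B_{tt'}$ with
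\[\mu_t-\sum_{t'\text{ heavy}}B_{tt'}\mu_{t'}\in U_t\ot\Fb^c.\]
Let $Q_t$ be an $n\times n$ matrix with kernel $U_t$.

Only finitely many $U_t$ have been chosen over all $W$. By~\eqref{eq:hyp} there is a single linear map $\psi:\Fb^c\to\Fb^{\lfloor c/\kappa\rfloor}$ that is injective on all the spaces $\nu(\Xi\cap(U_t\ot\Fb^c))$. For light $t$ put $b_t=\psi(\nu(\mu_t))$. Then $\mu_t$ solves the following linear system in the unknown $\mu\in\Xi$:
\begin{equation}\label{eq:sys}
Q_t\mu=Q_t\sum_{t'\text{ heavy}}B_{tt'}\mu_{t'},\qquad\psi(\nu(\mu))=b_t .
\end{equation}
By the choice of $\psi$, every solution has $\nu(\mu)=\nu(\mu_t)$.

There are finitely many systems~\eqref{eq:sys}, all of the same format. After one generic change of basis in the unknowns and one in the equations, each has a nonzero leading principal minor $\Delta_t$ whose order is the rank of its coefficient matrix. We solve the corresponding leading equations by Cramer's rule, setting the other unknowns to zero. This expresses $\Delta_t\nu(\mu_t)$ by polynomials of degree at most $Lc+2$ in the data. For heavy $t$ put $\Delta_t=1$.

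Now fix $J$, the set of heavy indices, the ranks of the systems, and the columns of $W$ outside $J$. By~\eqref{eq:pivot}, the entries of the vectors $\Delta_tw_{j_t}$ are the values of at most $pc$ fixed polynomials of degree at most $Lc+2$. Their variables are the coordinates in $\Xi$ of the heavy $\mu_t$, and the entries of the $b_t$, $z_t$, $B_{tt'}$ and $Q_t$. For large $p$ the number of variables is
\[N\le L^2pc/\kappa+pc/\kappa+3p^4\le(L^2+2)pc/\kappa .\]
The zero-pattern of these polynomials determines $W$. By Lemma~\ref{lem:RBG} there are at most $c^{3N}\le2^{\delta pc/4}$ patterns. There are at most $4^p(Lc+1)^p\le2^{\delta pc/4}$ choices for $J$, the heavy indices and the ranks, and $2^{(p-s)c}$ choices for the columns outside $J$. So the fraction of liftable $W$ is at most $2^{-\delta pc/2}\le\delta$.
\end{proof}

\subsection{A Tensor Rank Problem}

Choose $\delta\le\min\{\eps/5,1/2\}$ with $1/\delta$ an integer, and put $L=24/\delta$. For a given $K$, take $n$ from Lemma~\ref{lem:cover}, then $p$ and $g$ from Lemma~\ref{lem:thin} with $k=n-1$, and then $c$ and $\kappa$ from Lemma~\ref{lem:scalar}. Since $\kappa=O(\log^2K)$, we can fix $K$ so large that Lemma~\ref{lem:scalar} applies and
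\[K\ge L\kappa^3 .\]
We let the index $l$ of Lemma~\ref{lem:thin} run from $2$ to $n$, so that $a_{iu}\in\mathrm{span}(e_2,\dots,e_n)\ot\ZN^g$. Finally, let $D$ be a sufficiently large multiple of $c/\delta$. All these numbers are constants.

Take a covering instance from Lemma~\ref{lem:cover}. A \emph{table} is a triple $\theta=(\tau,W,j)$, where $\tau$ is a test, $W\in\{0,1\}^{c\times p}$ has columns $w_1,\dots,w_p$, and $j\le D$. A \emph{row} is a triple $(\theta,i,u)$ with $i\le p$ and $u\le g$. Let $r$ be the number of rows. We apply Lemma~\ref{lem:rel} in two ways, both with $m=ng$ and $\omega=pg$.
\begin{itemize}
\item For the $D$ tables with a given pair $(\tau,W)$ we use $d=c$ and $\sigma=\delta g$. This gives maps $V_\theta:\Fb^n\ot\Fb^g\to A_{\tau W}$, where $\dim A_{\tau W}=\delta gD$. The dimension bound of the lemma is $Lp$.
\item For the $D_\beta$ tables whose test is incident with a given block $\beta$ we use $d=nc$ and $\sigma=\delta pg/c$. This gives maps $V_{\theta\beta}:\Fb^n\ot\Fb^g\to A_\beta$, where $\dim A_\beta=\delta pgD_\beta/c$. The dimension bound of the lemma is $Lc$.
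\end{itemize}
Each $D_\beta$ is a bounded multiple of $D$. So finitely many matrices serve for all inputs, and they are built into the algorithm.

Let $A=\bigoplus_{\tau,W}A_{\tau W}\oplus\bigoplus_\beta(\Fb^n\ot A_\beta)$. For each table define $\Phi_\theta:\Fb^n\ot\Fb^g\to A$ by
\[\Phi_\theta(y\ot v)=V_\theta(y\ot v)+\sum_{\beta\sim\tau}(I\ot V_{\theta\beta})\big(M_{\tau\beta}(y)\ot v\big).\]
Here $V_{\theta\beta}$ acts on the column index of $M_{\tau\beta}(y)$ together with $v$. The map $\Phi_\theta$ is injective because $V_\theta$ is. Our tensor lies in $\Fb^r\ot A\ot(\Fb^c\oplus\Fb^r)$, and it is
\begin{equation}\label{eq:T}
T=\sum_{\theta,i,u}e_{\theta iu}\ot\Big(\Phi_\theta(e_1\ot e_u)\ot w_i+\Phi_\theta(a_{iu})\ot e_{\theta iu}\Big).
\end{equation}
It has integer entries and can be constructed in polynomial time.

\begin{lemma}\label{lem:yes}
If $S$ has a solution in $\F$, then $\rk_\F(T)\le(1+5\delta)r$.
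\end{lemma}
\begin{proof}
We work over $\F$. Take $y^\tau$ and $\alpha_\beta$ from Lemma~\ref{lem:cover}$(i)$. For each table apply Lemma~\ref{lem:thin} with $Y_{il}=y^\tau_lw_i$, obtaining vectors $x_{\theta u}$. Since $e_1=y^\tau-\sum_{l\ge2}y^\tau_le_l$, we get
\[T=\sum_{\theta,i,u}e_{\theta iu}\ot\Phi_\theta(a_{iu})\ot(e_{\theta iu}-x_{\theta u})+\sum_{\theta,i,u}e_{\theta iu}\ot\Phi_\theta(y^\tau\ot e_u)\ot w_i+T',\]
where $T'$ has rank at most $\delta r$. The first sum has rank at most $r$. The matrices $\Phi_\theta(y^\tau\ot e_u)\ot w_i$ lie in the sum of the spaces $A_{\tau W}\ot\col W$ and $(\alpha_\beta\ot A_\beta)\ot\F^c$. All these spaces are spanned by matrices of rank $1$. Their dimensions add up to at most $\delta r$ for the first kind and $3\delta r$ for the second. So the second sum has rank at most $4\delta r$.
\end{proof}

\begin{lemma}\label{lem:no}
If $S$ has no solution in $\Fb$, then $\rk_{\Fb}(T)\ge(2-4\delta)r$.
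\end{lemma}
\begin{proof}
The $r$ slices $e_{\theta iu}\ot\Phi_\theta(a_{iu})$ have rank $1$ and are independent. By Lemma~\ref{lem:H} it suffices to show the following. For arbitrary $x_{\theta iu}\in\Fb^c$, put
\[m_{\theta iu}=e_1\ot e_u\ot w_i+a_{iu}\ot x_{\theta iu}.\]
Then the space $\Lambda\subseteq\Fb^r$ of linear relations among the $r$ matrices $(\Phi_\theta\ot I)m_{\theta iu}$ has dimension at most $4\delta r$.

For $\lambda\in\Fb^r$ let $m_\theta(\lambda)=\sum_{i,u}\lambda_{\theta iu}m_{\theta iu}$. Let $\mu_{\theta u}(\lambda)\in\Fb^n\ot\Fb^c$ be its coefficient at $e_u$, and let $\lambda_{\theta u}=(\lambda_{\theta iu})_i\in\Fb^p$. No $a_{iu}$ involves $e_1\in\Fb^n$, so
\begin{equation}\label{eq:nu}
\nu(\mu_{\theta u}(\lambda))=W\lambda_{\theta u}.
\end{equation}

A relation $\lambda\in\Lambda$ holds separately in each summand of $A$. For $A_{\tau W}$, apply Lemma~\ref{lem:rel} to the spaces $R_\theta=m_\theta(\Fb^r)$, viewed in $\Fb^c\ot\Fb^{ng}$. We obtain $C_{\tau W}\subseteq\Fb^c$ of dimension at most $Lp$. For a block $\beta$, apply it to the spaces $(M_{\tau\beta}\ot I\ot I)m_\theta(\Fb^r)$, viewed in $\Fb^{nc}\ot\Fb^{ng}$. We obtain $\Xi_\beta\subseteq\Fb^n\ot\Fb^c$ of dimension at most $Lc$. Write $M^l_{\tau\beta}(y)$ for the $l$-th column of $M_{\tau\beta}(y)$, and define
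\[\Xi_\tau=\{\mu\in\Fb^n\ot\Fb^c:\ (M^l_{\tau\beta}\ot I)\mu\in\Xi_\beta\text{ for all $\beta\sim\tau$ and all $l$}\}.\]
The own block of $\tau$ shows that $\dim\Xi_\tau\le Lc$.

Each application of Lemma~\ref{lem:rel} costs codimension at most $(nc)^3ng$ in $\Lambda$, and there are at most $4r/D$ applications. As $D$ is large, there is a subspace $\Lambda'\subseteq\Lambda$ of codimension at most $\delta r$ on which every $\mu_{\theta u}(\lambda)$ lies in $\Xi_\tau\cap(\Fb^n\ot C_{\tau W})$. By~\eqref{eq:nu},
\begin{equation}\label{eq:Z}
\lambda_{\theta u}\in Z(\Xi_\tau,W,C_{\tau W})\qquad\text{for all $\lambda\in\Lambda'$, all $\theta=(\tau,W,j)$ and all $u$.}
\end{equation}

Next we extract subspaces for the covering instance. Let $U_\beta\subseteq\Fb^n$ maximize
\[\dim(\Xi_\beta\cap(U\ot\Fb^c))-(c/\kappa^3)\dim U\]
over all subspaces $U$. Comparison with $U=0$ gives $\dim U_\beta\le L\kappa^3\le K$. By Lemma~\ref{lem:cover}$(ii)$, the $U_\beta$ cover at most a $1/K\le\delta$ fraction of the tests. Comparison with $U_\beta+U'$ shows that, whenever $\dim U'\le\kappa$,
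\begin{equation}\label{eq:max}
\Xi_\beta\cap(U'\ot\Fb^c)\ \text{ has dimension at most $c/\kappa^2$ modulo }U_\beta\ot\Fb^c .
\end{equation}

We claim that $\Xi_\tau$ satisfies~\eqref{eq:hyp} if $\tau$ is not covered. Let $\dim U\le\kappa$. Let $U^0$ consist of those $y\in U$ with $M^l_{\tau\beta}(y)\in U_\beta$ for all $\beta\sim\tau$ and all $l$. At most $\kappa$ of the pairs $(\beta,l)$ suffice to cut out $U^0$ in $U$. For each of them, \eqref{eq:max} with $U'=M^l_{\tau\beta}(U)$ shows that the condition $(M^l_{\tau\beta}\ot I)\mu\in U_\beta\ot\Fb^c$ has codimension at most $c/\kappa^2$ in $\Xi_\tau\cap(U\ot\Fb^c)$. So $\Xi_\tau\cap(U^0\ot\Fb^c)$ has codimension at most $c/\kappa$ in that space. Since $\tau$ is not covered, every $y\in U^0$ has $y_1=0$, and $\nu$ vanishes on $U^0\ot\Fb^c$. This proves the claim.

We now bound $\dim\Lambda'$. The tables with a covered test contain at most $\delta r$ rows. By the claim and Lemma~\ref{lem:scalar}, so do the remaining tables whose $W$ is liftable for $\Xi_\tau$. In every other table,~\eqref{eq:Z} confines the $pg$ coordinates of $\lambda\in\Lambda'$ to a subspace of dimension at most $\delta pg$. Hence $\dim\Lambda'\le3\delta r$, and $\dim\Lambda\le4\delta r$.
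\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
If the algorithm of Lemma~\ref{lem:cover} reports that $S$ is unsolvable, output the $2\times2\times2$ unit tensor and $r=1$. Otherwise output the tensor~\eqref{eq:T} and its number of rows. Since $5\delta\le\eps$, Lemmas~\ref{lem:yes} and~\ref{lem:no} give $(i)$ and $(ii)$.
\end{proof}

\section{Open Questions}

Is the rank of a $3$-dimensional tensor \NP-hard to approximate within every constant factor? We were not able to prove this. A reduction with a factor above $3$ would have to produce tensors whose rank is more than three times each of their flattening ranks, unless $\mathbf P=\NP$. As far as we know, the best lower bounds for explicit $n\times n\times n$ tensors over $\CN$ are still $3n-o(n)$~\cite{AFT}.

Is the factor $2-\eps$ hard for $\exists\RN$ over $\RN$, and undecidable over $\QN$? The tensor~\eqref{eq:T} cannot show the former. The real part of a complex rank-$1$ tensor has real rank at most $3$, so taking real parts in the proof of Lemma~\ref{lem:yes} gives $\rk_\RN(T)\le(1+15\delta)r$ as soon as $S$ has a complex solution. For the same reason, the complex rank approximates the real rank within a factor of $3$. Where between $1+\gamma$ and $3$ does the real problem stop being $\exists\RN$-hard, assuming $\exists\RN$ is harder than $\exists\CN$?

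\end{document}
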